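\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\esssup}{ess\,sup}

\numberwithin{equation}{section}
\begin{document}
\title{Isomorphisms of group measure space algebras on $L^{p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For $1<p<\infty$, $p\neq 2$, we prove that a $\mathrm{II}_{1}$ equivalence relation is determined by the $L^{p}$ version of its von Neumann algebra, regarded only as an algebra over $\mathbb{C}$. Every isomorphism between two such algebras carries the diagonal onto an inner conjugate of the diagonal. We also classify, up to weak$^{*}$ continuous isomorphism, the corresponding algebras of free ergodic probability measure preserving actions of nondiscrete unimodular groups.
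\end{abstract}
\maketitle

\section{Introduction}
Let $\cR$ be a $\mathrm{II}_{1}$ relation, that is, an ergodic measure preserving countable Borel equivalence relation on a standard nonatomic probability space $(X,\mu)$. A Borel function $T$ on $\cR$ gives a matrix $T_{x}$ on each class $[x]$, acting by
\begin{equation}\label{kernel}
(T_{x}\zeta)(y)=\sum_{z\in[x]}T(y,z)\zeta(z),\quad y\in[x],\,\zeta\in l^{p}([x]).
\end{equation}
The functions with $\|T\|=\esssup_{x}\|T_{x}\|<\infty$, taken modulo null sets, form a Banach algebra $W^{p}(\cR)$ under matrix multiplication. Its diagonal is $L^{\infty}(X)$.

The algebra $W^{2}(\cR)$ is the $\mathrm{II}_{1}$ factor of $\cR$. When $\cR$ is the orbit relation of a free action of a countable group, it is the group measure space factor of Murray and von Neumann. The pair $L^{\infty}(X)\subset W^{2}(\cR)$ determines $\cR$ \cite{Singer,Feldman}, but the factor alone does not \cite{ConnesJones}. To recover $\cR$ from the factor, one usually proves that the diagonal is unique up to conjugacy. This is a deep theorem in the cases where it is known, such as actions of free groups \cite{PopaVaes}.

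For $p\neq 2$, much is known about \emph{isometric} isomorphisms of algebras of this kind. Gardella and Thiel \cite{GardellaThiel} showed that a locally compact group is determined by the isometric isomorphism class of its algebra of convolution operators on $L^{p}$. Choi, Gardella and Thiel \cite{Choi} showed that the reduced $L^{p}$ crossed products \cite{Phillips} of topologically free actions are isometrically isomorphic exactly when the actions are continuously orbit equivalent. See \cite{Gundelach} for embeddings and \cite{Wang} for weak$^{*}$ closed crossed products. The rigidity theorems just quoted rest on Lamperti's description of the isometries of $L^{p}$, which is lost under an arbitrary isomorphism. Arbitrary Banach algebra isomorphisms have been studied for uniform Roe algebras \cite{Braga}, but those algebras contain the finite rank operators and $W^{p}(\cR)$ does not.

To our knowledge, the isomorphism problem for the algebras $W^{p}(\cR)$ was open for every $p\neq 2$. The following theorem solves it. No continuity is assumed in (i).
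\begin{theorem}\label{main1}
Let $1<p,q<\infty$ with $p\neq 2$. Let $\cR$ and $\cS$ be $\mathrm{II}_{1}$ relations on $(X,\mu)$ and $(Y,\nu)$. The following conditions are equivalent.
\begin{enumerate}[(i)]
\item $W^{q}(\cS)$ and $W^{p}(\cR)$ are isomorphic as algebras over $\mathbb{C}$.
\item $p=q$, and $\cR$ is isomorphic to $\cS$.
\end{enumerate}
Moreover, for every algebra isomorphism $\theta:W^{q}(\cS)\to W^{p}(\cR)$, there are an invertible $u\in W^{p}(\cR)$ and an isomorphism $\Phi:X\to Y$ of $\cR$ onto $\cS$ such that
\begin{equation}\label{conjugate}
\theta(b)=u\,(b\circ\Phi)\,u^{-1},\quad b\in L^{\infty}(Y).
\end{equation}
\end{theorem}
Thus the diagonal is unique up to inner conjugacy, with no hypothesis on $\cR$.

Next let $G$ be a noncompact, second countable, unimodular locally compact group with a free ergodic measure preserving Borel action on a standard probability space $\Omega$. Write $(\rho_{g}\zeta)(h)=\zeta(hg)$ for $\zeta\in L^{p}(G)$. Let $W^{p}(G,\Omega)$ be the algebra of bounded Borel fields $(T_{\omega})_{\omega\in\Omega}$ of operators on $L^{p}(G)$ such that
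\[T_{g\omega}=\rho_{g}T_{\omega}\rho_{g}^{-1},\quad g\in G,\,\omega\in\Omega,\]
taken modulo null sets. It acts on $L^{p}(\Omega;L^{p}(G))$ and contains $L^{\infty}(\Omega)$ and the left translations. For $p=2$ it is the crossed product $L^{\infty}(\Omega)\rtimes G$. For discrete $G$ it is the algebra of the orbit relation.

A \emph{cross section} is a Borel set $X\subset\Omega$ such that $GX$ is conull and $(g,x)\mapsto gx$ is injective on $O\times X$ for some open neighborhood $O$ of the identity. We need the following facts \cite[Theorem 4.2 and Proposition 4.3]{Kyed}. Cross sections exist. Each carries a unique probability measure $\mu$ such that the above map sends the product of Haar measure and $\mu$ to a multiple of the measure on $OX$. The restriction of the orbit relation to $(X,\mu)$ is a $\mathrm{II}_{1}$ relation. Two actions are \emph{stably orbit equivalent} if they have cross sections with isomorphic relations.
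\begin{theorem}\label{main2}
Let $1<p<\infty$, $p\neq 2$. For $i=1,2$, let $G_{i}$ be a nondiscrete, noncompact, second countable, unimodular locally compact group with a free ergodic measure preserving action on a standard probability space $\Omega_{i}$. The following conditions are equivalent.
\begin{enumerate}[(i)]
\item There is a weak$^{*}$ continuous algebra isomorphism from $W^{p}(G_{2},\Omega_{2})$ onto $W^{p}(G_{1},\Omega_{1})$.
\item The two actions are stably orbit equivalent.
\end{enumerate}
\end{theorem}
Both assertions of Theorem \ref{main1} are false for $p=q=2$. The first fails by the example of Connes and Jones \cite{ConnesJones}. The second already fails for an irrational rotation: the factor $L^{\infty}(\mathbb{T})\rtimes\mathbb{Z}$ has an automorphism that exchanges $L^{\infty}(\mathbb{T})$ with the group von Neumann algebra of $\mathbb{Z}$, and these two subalgebras are not inner conjugate.

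For $p\neq 2$, every invariant of orbit equivalence becomes an invariant of the algebra. For example, free ergodic actions of free groups of different ranks have nonisomorphic algebras, by \cite{Gaboriau}. If $G_{1}$ and $G_{2}$ are connected simple Lie groups with trivial center and real rank at least two, then Theorem \ref{main2} and Zimmer's theorem \cite{Zimmer} show that the algebra, with its weak$^{*}$ topology, determines both the group and the action.

Section 2 contains the proof of Theorem \ref{main1} and a description of all weak$^{*}$ continuous isomorphisms. We average over random signs to show that $\theta(L^{\infty}(Y))$ has atoms on almost every class. This uses the difference between the way independent signs and disjointly supported vectors add up in $L^{p}$. The same difference is exploited in \cite[Lemma 3.4]{Boedihardjo1} for multiplication operators, and a related compactness argument is used in \cite{Boedihardjo2} for representations of $C^{*}$-algebras on $l^{p}$. From the atoms we obtain a conjugacy between corners of the two diagonals, which we then extend, following the pattern of Popa's criterion for conjugacy of Cartan subalgebras \cite[Theorem A.1]{Popa}. Theorem \ref{main2} is proved in Section 3. There the fibers are copies of $L^{p}$, on which a spectral measure need not have any atoms, and weak$^{*}$ continuity is used to find them. Section 4 lists two questions that we leave open.

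We fix the following conventions. Scalars are complex, $1<p,q<\infty$, and $p\neq 2$. The letters $\cR$ and $\cS$ denote $\mathrm{II}_{1}$ relations on $(X,\mu)$ and $(Y,\nu)$. The saturation of a null set is null, and we discard such sets without comment. We take $Y=\{0,1\}^{\mathbb{N}}$ with the uniform product measure, and $\cD_{n}$ is the partition of $Y$ into cylinders of length $n$.

A \emph{partial isomorphism} of $\cR$ is a Borel bijection $s$ between Borel subsets of $X$ with $s(x)\in[x]$. The indicator function of $\{(s(x),x)\}$ is denoted by $U_{s}$. Thus
\[U_{s}U_{t}=U_{s\circ t},\qquad aU_{s}=U_{s}(a\circ s),\quad a\in L^{\infty}(X).\]
Two sets of equal measure are the domain and the range of a partial isomorphism, and $\cR$ is the union of the graphs of countably many partial isomorphisms with domain $X$ \cite{Feldman}. We use the Lusin--Novikov theorem \cite[Theorem 18.10]{Kechris}: a Borel set with countable sections in a product of standard Borel spaces is a countable union of Borel graphs. We write $(\diag T)(x)=T(x,x)$.

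Let $E$ be either $\mathbb{C}$ or $L^{p}=L^{p}[0,1]$. Allowing $T$ in (\ref{kernel}) to take values in $B(E)$, with the Borel structure of the strong operator topology, gives an algebra $W^{p}(\cR;E)$ with fibers $l^{p}([x];E)$. Operators on $E$ are regarded as constant diagonal elements of this algebra. For $\xi\in E$ and $\eta\in E^{*}$, the operator $\langle\,\cdot\,,\eta\rangle\xi$ is denoted by $\xi\otimes\eta$. We fix a rank one projection $e=\xi_{0}\otimes\eta_{0}$ of norm one and identify $W^{p}(\cR)$ with $eW^{p}(\cR;E)e$.

Give $\cR$ the measure obtained by integrating the counting measures of the classes against $\mu$. Then $W^{p}(\cR;E)$ acts fiberwise on the separable reflexive space $L^{p}(\cR;E)$. For all our algebras, the \emph{weak$^{*}$ topology} means the weak operator topology on bounded sets. Multiplication is separately continuous. A bounded sequence $(T_{n})$ in $W^{p}(\cR;E)$ converges if and only if the functions $\langle T_{n}(\cdot,\cdot)\xi,\eta\rangle$ converge weak$^{*}$ in $L^{\infty}(\cR)$ for all $\xi$ and $\eta$. In particular, almost everywhere convergence of these functions suffices, and $\diag$ is continuous. Closed balls are compact and metrizable, since a norm bound is expressed by countably many weak$^{*}$ closed inequalities on these functions.

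\section{Proof of Theorem \ref{main1}}
The assumption $p\neq 2$ enters only through the first lemma.
\begin{lemma}\label{signs}
Let $Z$ be a Banach space and let $\pi:C(Y)\to B(Z)$ be a bounded linear map. Assume that for all $z\in Z$ and $z^{*}\in Z^{*}$, the measure $b\mapsto\langle\pi(b)z,z^{*}\rangle$ has no atoms. If $T\in B(Z)$ factors through $l^{p}$, then
\[\sum_{C\in\cD_{n}}\pi(1_{C})T\pi(1_{C})\to 0\]
in the weak operator topology.
\end{lemma}
\begin{proof}
Write $T=\beta\alpha$ with $\alpha:Z\to l^{p}$ and $\beta:l^{p}\to Z$, and let $p'$ be the conjugate exponent. Fix $z$ and $z^{*}$. Define $A:C(Y)\to l^{p}$ and $A':C(Y)\to l^{p'}$ by
\[Ab=\alpha\pi(b)z,\qquad A'b=\beta^{*}\pi(b)^{*}z^{*}.\]
Let $r_{n}=\sum_{C\in\cD_{n}}\epsilon_{C}1_{C}$, where the $\epsilon_{C}$ are independent symmetric signs. Then
\begin{equation}\label{average}
\sum_{C\in\cD_{n}}\langle\pi(1_{C})T\pi(1_{C})z,z^{*}\rangle=\mathbb{E}\langle Ar_{n},A'r_{n}\rangle.
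\end{equation}
Suppose that $p<2$. Every operator from $C(Y)$ into $l^{p}$ is 2-summing \cite[Theorem 3.5]{Diestel} and so factors through a Hilbert space. By Pitt's theorem \cite[Proposition 2.c.3]{Lindenstrauss}, every operator from a Hilbert space into $l^{p}$ is compact. Hence $A$ is compact.

Let $\sigma_{1},\sigma_{2},\ldots$ be the coordinates of $A$. By assumption they are measures without atoms. Given $\delta>0$, compactness gives $m$ such that $\|Ab\|\leq\delta\|b\|+\sum_{j\leq m}|\sigma_{j}(b)|$ for all $b$. For each $j$,
\[\mathbb{E}|\sigma_{j}(r_{n})|^{2}=\sum_{C\in\cD_{n}}|\sigma_{j}(C)|^{2}\leq\|\sigma_{j}\|\max_{C\in\cD_{n}}|\sigma_{j}(C)|\to 0.\]
So $\mathbb{E}\|Ar_{n}\|\to 0$. Since $\|A'r_{n}\|\leq\|A'\|$, the right hand side of (\ref{average}) tends to $0$. If $p>2$, then $p'<2$ and we exchange the roles of $A$ and $A'$.
\end{proof}
The next three lemmas are stated for corners, as required in Section 3. In them, $M=W^{p}(\cR;E)$, $P$ is an idempotent in $M$, and
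\[\theta:W^{q}(\cS)\to PMP\]
is an algebra isomorphism. The proof of boundedness below is the standard argument of Johnson \cite{Johnson}.
\begin{lemma}\label{continuity}
The map $\theta$ is bounded. If $C_{1}\supset C_{2}\supset\ldots$ are Borel subsets of $Y$ with null intersection, then $\theta(1_{C_{n}})\to 0$ weak$^{*}$.
\end{lemma}
\begin{proof}
Choose disjoint sets $Y_{n}\subset Y$ with $\nu(Y_{n})=2^{-n}$, and let $N_{n}=1_{Y_{n}}W^{q}(\cS)1_{Y_{n}}$. For a fixed $n$, there are partial isomorphisms $s_{1},\ldots,s_{2^{n}}$ with domain $Y_{n}$ whose ranges partition $Y$. Every $T\in W^{q}(\cS)$ satisfies
\[T=\sum_{i,j}U_{s_{i}}\big(U_{s_{i}^{-1}}TU_{s_{j}}\big)U_{s_{j}^{-1}}.\]
So if $\theta$ is bounded on one $N_{n}$, it is bounded. Otherwise, choose $T_{n}\in N_{n}$ with $\|T_{n}\|\leq 2^{-n}$ and $\|\theta(T_{n})\|>n\|\theta(1_{Y_{n}})\|^{2}$, and put $T=\sum T_{n}$. Since $\theta(T_{n})=\theta(1_{Y_{n}})\theta(T)\theta(1_{Y_{n}})$, we get $\|\theta(T)\|>n$ for all $n$, which is impossible.

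Let $Q\in PMP$ be a weak$^{*}$ cluster point of the bounded sequence $\theta(1_{C_{n}})$. Then $\theta(1_{C_{n}})Q=Q$ for all $n$. Hence $1_{C_{n}}\theta^{-1}(Q)=\theta^{-1}(Q)$ for all $n$, and so $Q=0$.
\end{proof}
If $\phi$ maps a subset of $X$ into $Y$, we extend $b\circ\phi$ by $0$ outside that subset.
\begin{lemma}\label{intertwine}
Assume that there is $T\in M$ such that $T_{x}$ factors through $l^{p}$ for almost every $x$ and
\begin{equation}\label{nonzero}
\sum_{C\in\cD_{n}}\theta(1_{C})T\theta(1_{C})\quad\text{does not tend to $0$ weak$^{*}$}.
\end{equation}
Then there are a Borel set $X_{0}\subset X$ of positive measure, a Borel map $\phi:X_{0}\to Y$, and elements $v\in PMe$ and $w\in eMP$ such that $\diag(wv)$ vanishes nowhere on $X_{0}$ and
\begin{equation}\label{relations}
\theta(b)v=v\,(b\circ\phi),\qquad w\,\theta(b)=(b\circ\phi)\,w,
\end{equation}
for every bounded Borel function $b$ on $Y$.
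\end{lemma}
\begin{proof}
Choose a Borel representative of $\theta(1_{C})$ for each cylinder $C$. Only countably many linear relations and norm inequalities are needed to extend $1_{C}\mapsto\theta(1_{C})_{x}$ to $C(Y)$. So for almost every $x$ we obtain a bounded linear map
\[\pi_{x}:C(Y)\to B(l^{p}([x];E)),\]
which depends only on $[x]$. For a partial isomorphism $s$ with domain $X$, and for $\xi\in E$ and $\eta\in E^{*}$, let $\sigma_{x}$ be the measure on $Y$ determined by
\[\sigma_{x}(C)=\langle\theta(1_{C})(s(x),x)\xi,\eta\rangle,\quad C\text{ a cylinder}.\]
Let $s$ run through a countable family whose graphs cover $\cR$, and let $\xi$ and $\eta$ run through countable dense sets.

Suppose that for each of these choices, $\sigma_{x}$ has no atoms for almost every $x$. The measures without atoms form a closed subspace of $C(Y)^{*}$, and the vectors supported at one point span dense subspaces of $l^{p}([x];E)$ and of its dual. Hence Lemma \ref{signs} applies to $\pi_{x}$ and $T_{x}$ for almost every $x$. The sums in (\ref{nonzero}) are uniformly bounded, being the averages of $\theta(r_{n})T\theta(r_{n})$. So they tend to $0$ weak$^{*}$, contrary to the assumption.

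We may therefore fix $s,\xi,\eta$ such that $\sigma_{x}$ has an atom for all $x$ in a non-null set. Let $C_{n}(y)$ be the member of $\cD_{n}$ containing $y$. Since $\sigma_{x}(\{y\})=\lim_{n}\sigma_{x}(C_{n}(y))$, the set $\{(x,y):\sigma_{x}(\{y\})\neq 0\}$ is Borel, and it has countable sections. By the Lusin--Novikov theorem, there are a Borel set $X_{0}$ of positive measure and a Borel map $\phi:X_{0}\to Y$ with
\[\sigma_{x}(\{\phi(x)\})\neq 0,\quad x\in X_{0}.\]
Put $v_{0}=\xi\otimes\eta_{0}$ and $w_{0}=(\xi_{0}\otimes\eta)U_{s^{-1}}$. For a cylinder $C$, the element $w_{0}\theta(1_{C})v_{0}$ of $W^{p}(\cR)$ has diagonal $x\mapsto\sigma_{x}(C)$. For $n\geq 1$, let
\[v_{n}=\sum_{C\in\cD_{n}}\theta(1_{C})v_{0}1_{\phi^{-1}(C)},\qquad w_{n}=\sum_{C\in\cD_{n}}1_{\phi^{-1}(C)}w_{0}\theta(1_{C}).\]
These are the averages of $\theta(r_{n})v_{0}(r_{n}\circ\phi)$ and $(r_{n}\circ\phi)w_{0}\theta(r_{n})$, so they are uniformly bounded. Let $v$ and $w$ be their weak$^{*}$ limits along a subsequence.

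If $C$ is a cylinder and $n$ is large, then $v_{n}$ and $w_{n}$ satisfy (\ref{relations}) with $b=1_{C}$. Hence so do $v$ and $w$. By Lemma \ref{continuity}, the Borel sets $C$ for which (\ref{relations}) holds with $b=1_{C}$ form a monotone class. So (\ref{relations}) holds for all indicator functions and, since $\theta$ is bounded, for all bounded Borel functions.

Finally, (\ref{relations}) gives
\[w_{n}v=\sum_{C\in\cD_{n}}1_{\phi^{-1}(C)}w_{0}v1_{\phi^{-1}(C)},\]
so $\diag(wv)=\diag(w_{0}v)$ on $X_{0}$. For $x\in X_{0}$, we have $\diag(w_{0}v_{n})(x)=\sigma_{x}(C_{n}(\phi(x)))$. Passing to the limit, $\diag(wv)(x)=\sigma_{x}(\{\phi(x)\})\neq 0$ for almost every $x\in X_{0}$.
\end{proof}
\begin{lemma}\label{corner}
Under the assumption of Lemma \ref{intertwine}, there are sets $X_{1}\subset X$ and $Y_{1}\subset Y$ of positive measure, an isomorphism $\phi:X_{1}\to Y_{1}$ of $\cR|_{X_{1}}$ onto $\cS|_{Y_{1}}$ (with the normalized measures), and elements $V\in PMe$ and $W\in eMP$ such that
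\[WV=1_{X_{1}},\qquad VW=\theta(1_{Y_{1}}),\qquad \theta(b)V=V(b\circ\phi),\quad b\in L^{\infty}(Y).\]
\end{lemma}
\begin{proof}
Take $X_{0},\phi,v,w$ from Lemma \ref{intertwine} and let $k=wv\in W^{p}(\cR)$. We first show that $\phi$ is countable-to-one.

Let $a$ be a bounded Borel function on $X$. By (\ref{relations}), the element $vaw$ of $PMP$ commutes with $\theta(L^{\infty}(Y))$. An element of $W^{q}(\cS)$ that commutes with $L^{\infty}(Y)$ is diagonal. Hence
\begin{equation}\label{commutant}
vaw=\theta(b_{a})
\end{equation}
for some bounded Borel function $b_{a}$ on $Y$. It follows that $kak=w\theta(b_{a})v=k\,(b_{a}\circ\phi)$. Comparing diagonals, we get
\begin{equation}\label{measure}
\int a\,dm_{x}=b_{a}(\phi(x)),\quad\text{where}\quad m_{x}=\frac{1}{k(x,x)}\sum_{z\in[x]}k(x,z)k(z,x)\delta_{z},
\end{equation}
for almost every $x\in X_{0}$. The series converges absolutely by H\"older's inequality. Apply (\ref{measure}) to the indicator functions of a countable algebra that generates the Borel sets of $X$. After removing a null set from $X_{0}$, we find that $\phi(x)=\phi(x')$ implies $m_{x}=m_{x'}$. Now $m_{x'}(\{x'\})=k(x',x')\neq 0$, while $m_{x}$ is concentrated on $[x]$. So $\phi(x)=\phi(x')$ implies $x'\in[x]$.

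By the Lusin--Novikov theorem, there is a Borel set $X_{1}\subset X_{0}$ of positive measure on which $\phi$ is injective and $|k(x,x)|$ is bounded away from $0$. By (\ref{relations}), $k$ commutes with every $b\circ\phi$. Therefore $1_{X_{1}}k1_{X_{1}}$ is diagonal. Let $h(x)=1/k(x,x)$ on $X_{1}$ and $h=0$ elsewhere, and put
\[V=v1_{X_{1}},\qquad W=hw.\]
Then $WV=1_{X_{1}}$. By (\ref{commutant}), the idempotent $VW=vhw$ equals $\theta(1_{Y_{1}})$ for some Borel set $Y_{1}$. From now on we restrict $\phi$ to $X_{1}$, so that $\theta(b)V=V(b\circ\phi)$. The map $\Theta(S)=W\theta(S)V$ is an isomorphism
\[\Theta:1_{Y_{1}}W^{q}(\cS)1_{Y_{1}}\to 1_{X_{1}}W^{p}(\cR)1_{X_{1}},\]
with inverse $S\mapsto\theta^{-1}(VSW)$, and $\Theta(b1_{Y_{1}})=b\circ\phi$. In particular, for a Borel set $C\subset Y$, the set $\phi^{-1}(C)$ is null if and only if $C\cap Y_{1}$ is null. The set $\phi(X_{1})$ is Borel because $\phi$ is injective. Taking $C=Y\setminus Y_{1}$ and $C=Y\setminus\phi(X_{1})$, we see that, up to null sets, $\phi$ is a bijection of $X_{1}$ onto $Y_{1}$ that preserves null sets in both directions.

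Let $s$ be a partial isomorphism of $\cS|_{Y_{1}}$. Put $t=\phi^{-1}\circ s\circ\phi$ and $S=\Theta(U_{s})$. Then $aS=S(a\circ t)$ for all $a\in L^{\infty}(X_{1})$, so $S(z,x)=0$ unless $z=t(x)$. Since $\Theta$ is injective, $S1_{D}\neq 0$ for every non-null subset $D$ of the domain of $t$. Hence $t(x)\in[x]$ for almost every $x$ in that domain. The same argument applies to $\Theta^{-1}$. Thus $\phi$ carries $\cR|_{X_{1}}$ onto $\cS|_{Y_{1}}$. The Radon--Nikodym derivative of $\phi$ is invariant, and so is constant by ergodicity.
\end{proof}
\begin{proof}[Proof of Theorem \ref{main1}]
It is clear that (ii) implies (i). Let $\theta:W^{q}(\cS)\to W^{p}(\cR)$ be an algebra isomorphism. The assumption of Lemma \ref{intertwine} holds with $E=\mathbb{C}$ and $P=T=1$, because the fibers are copies of $l^{p}$ and every sum in (\ref{nonzero}) equals $1$. Take $X_{1},Y_{1},\phi,V,W$ from Lemma \ref{corner}. We may replace $X_{1}$ by a subset $X_{1}'$, and $Y_{1},V,W$ by $\phi(X_{1}')$, $V1_{X_{1}'}$, $1_{X_{1}'}W$. So we may assume that $\nu(Y_{1})=1/n$ for an integer $n$. Choose partial isomorphisms $s_{1},\ldots,s_{n}$ of $\cS$ with domain $Y_{1}$ whose ranges partition $Y$.

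Let $\tau(T)=\int T(x,x)\,d\mu(x)$ for $T\in W^{p}(\cR)$. By H\"older's inequality, $\sum_{z}|S(x,z)T(z,x)|\leq\|S\|\|T\|$. Since $\cR$ preserves $\mu$, it follows that $\tau(ST)=\tau(TS)$. Therefore
\[1=\sum_{i=1}^{n}\tau\big(\theta(U_{s_{i}}U_{s_{i}^{-1}})\big)=n\tau(\theta(1_{Y_{1}}))=n\tau(VW)=n\tau(WV)=n\mu(X_{1}).\]
So there are partial isomorphisms $t_{1},\ldots,t_{n}$ of $\cR$ with domain $X_{1}$ whose ranges partition $X$. Define $\Phi=s_{i}\circ\phi\circ t_{i}^{-1}$ on $t_{i}(X_{1})$. This is an isomorphism of $\cR$ onto $\cS$. The elements
\[u=\sum_{i=1}^{n}\theta(U_{s_{i}})VU_{t_{i}^{-1}}\qquad\text{and}\qquad\sum_{i=1}^{n}U_{t_{i}}W\theta(U_{s_{i}^{-1}})\]
are inverse to each other. For $b\in L^{\infty}(Y)$,
\[\theta(b)\theta(U_{s_{i}})VU_{t_{i}^{-1}}=\theta(U_{s_{i}})V(b\circ s_{i}\circ\phi)U_{t_{i}^{-1}}=\theta(U_{s_{i}})VU_{t_{i}^{-1}}(b\circ\Phi).\]
Summing over $i$ gives (\ref{conjugate}).

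It remains to show that $p=q$. Identify $\cS$ with $\cR$ by $\Phi$, and let $\theta_{1}(T)=u^{-1}\theta(T)u$. Then $\theta_{1}$ fixes $L^{\infty}(X)$ pointwise. So for every partial isomorphism $s$, the element $\theta_{1}(U_{s})$ has the same support as $U_{s}$, and $\theta_{1}(U_{s}1_{D})=\theta_{1}(U_{s})1_{D}$ for all Borel sets $D$. Hence there is a Borel function $c$ on $\cR$ such that
\begin{equation}\label{cocycle}
\theta_{1}(U_{s})(x,z)=c(x,z)U_{s}(x,z)
\end{equation}
for every $s$. We have $|c|\leq\|\theta_{1}\|$ and $c(x,x)=1$, and multiplicativity gives $c(x,y)c(y,z)=c(x,z)$. The function $d(x)=\sup_{z\in[x]}|c(x,z)|$ satisfies $1\leq d\leq\|\theta_{1}\|$ and $|c(x,z)|=d(x)/d(z)$. Replacing $u$ by $ud$, which does not affect (\ref{conjugate}), we may assume that $|c|=1$.

Let $T$ be the sum of the elements $U_{s}$ for $m$ partial isomorphisms with a common non-null domain and disjoint ranges. The norm of $T$ in $W^{q}(\cR)$ is $m^{1/q}$. By (\ref{cocycle}), the norm of $\theta_{1}(T)$ in $W^{p}(\cR)$ is $m^{1/p}$. Since $\theta_{1}$ and its inverse are bounded and $m$ is arbitrary, $p=q$.
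\end{proof}
All elements constructed above are obtained from given elements, $L^{\infty}(X)$ and the $U_{s}$ by algebraic operations and bounded weak$^{*}$ limits. So Theorem \ref{main1} holds, with the same proof, for the smallest weak$^{*}$ closed subalgebras that contain the diagonal and all the $U_{s}$. For a free action of a countable group $\Gamma$, this is the weak$^{*}$ closed algebra generated by $L^{\infty}(X)$ and $\Gamma$.

The proof also shows that a weak$^{*}$ continuous isomorphism differs from an isometric one by an inner automorphism.
\begin{theorem}\label{description}
Let $\theta:W^{p}(\cS)\to W^{p}(\cR)$ be a weak$^{*}$ continuous algebra isomorphism. Then there are an invertible $u\in W^{p}(\cR)$, an isomorphism $\Phi$ of $\cR$ onto $\cS$ and a Borel cocycle $c:\cR\to\mathbb{T}$ such that
\[(u^{-1}\theta(T)u)(x,z)=c(x,z)\,T(\Phi(x),\Phi(z)),\quad T\in W^{p}(\cS).\]
In particular, $T\mapsto u^{-1}\theta(T)u$ is isometric.
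\end{theorem}
\begin{proof}
We keep the notation and the identifications of the last proof. The sums $\sum_{C\in\cD_{n}}1_{C}T1_{C}$ have norm at most $\|T\|$ and converge weak$^{*}$ to $\diag T$. Since $\theta_{1}$ is weak$^{*}$ continuous and fixes the diagonal, $\diag\theta_{1}(T)=\diag T$ for all $T$. Applying this to $TU_{s}$ and using (\ref{cocycle}), we get
\[\theta_{1}(T)(x,s(x))\,c(s(x),x)=T(x,s(x)).\]
This is the required formula. On each class, multiplying the entries by $c$ amounts to conjugating by a diagonal isometry.
\end{proof}

\section{Proof of Theorem \ref{main2}}
The following lemma is the $L^{p}$ form of the usual reduction of a crossed product to a cross section (see \cite[Section 4]{Kyed} for $p=2$).
\begin{lemma}\label{section}
Let $G$ act on $\Omega$ as in Theorem \ref{main2}, and let $\cR$ be the relation on a cross section $X$. Then there is an isometric algebra isomorphism from $W^{p}(\cR;L^{p})$ onto $W^{p}(G,\Omega)$ that is a weak$^{*}$ homeomorphism.
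\end{lemma}
\begin{proof}
Choose $h_{1}=1,h_{2},\ldots$ in $G$ such that the sets $h_{n}O$ cover $G$. We may assume that $\Omega=GX$. Given $\omega\in\Omega$, take the least $n$ with $\omega\in h_{n}OX$, write $\omega=h_{n}gx$ with $g\in O$ and $x\in X$, and put $\kappa(\omega)=x$. The map $\kappa$ is Borel, and the set
\[K_{x}=\{g\in G:\kappa(gx)=x\}\]
contains $O$. For $y\in[x]$, let $\gamma(y,x)$ be the element of $G$ that sends $x$ to $y$. Then $\{g:\kappa(gx)=y\}=K_{y}\gamma(y,x)$, and these sets partition $G$ as $y$ runs through $[x]$. So
\begin{equation}\label{cells}
\zeta\mapsto\big((\rho_{\gamma(y,x)}\zeta)|_{K_{y}}\big)_{y\in[x]}
\end{equation}
is an isometry from $L^{p}(G)$ onto the $l^{p}$ sum of the spaces $L^{p}(K_{y})$.

Since $G$ is not discrete, Haar measure has no atoms. After a change of density we may identify the measure space $G$ with $[0,1]$, and $K_{y}$ with a subset of $[0,1]$ of positive measure. The map
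\begin{equation}\label{distribution}
t\mapsto|K_{y}\cap[0,t]|/|K_{y}|
\end{equation}
is jointly Borel in $y$ and $t$. It is an isomorphism, modulo null sets, from $K_{y}$ with its normalized measure onto $[0,1]$. This gives a Borel field of isometries from $L^{p}(K_{y})$ onto $L^{p}$. Combining it with (\ref{cells}), we obtain a Borel field of surjective isometries
\[J_{x}:L^{p}(G)\to l^{p}([x];L^{p}),\quad x\in X,\]
such that $J_{gx}\rho_{g}=J_{x}$ whenever $x$ and $gx$ are in $X$.

For $T\in W^{p}(\cR;L^{p})$, take a representative with $\|T_{x}\|\leq\|T\|$ for every $x$, and define
\[\widetilde{T}_{gx}=\rho_{g}J_{x}^{-1}T_{x}J_{x}\rho_{g}^{-1},\quad g\in G,\,x\in X.\]
This is well defined and belongs to $W^{p}(G,\Omega)$. Conversely, if $S\in W^{p}(G,\Omega)$, then $J_{x}S_{x}J_{x}^{-1}$ depends only on $[x]$, and so $S=\widetilde{T}$ for some $T$. An invariant Borel subset of $\Omega$ is null if and only if its intersection with $X$ is $\mu$-null. Hence $T\mapsto\widetilde{T}$ is an isometric algebra isomorphism.

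The measure on $h_{n}OX$ is a multiple of the product of Haar measure and $\mu$. So a matrix coefficient of $\widetilde{T}$ with respect to two vectors supported in $h_{n}OX$ is an integral over $O$ of matrix coefficients of $T$. By dominated convergence, $T\mapsto\widetilde{T}$ is weak$^{*}$ continuous on the unit ball. That ball is compact, so the map is a homeomorphism.
\end{proof}
\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{section}, (ii) implies (i).

Assume (i). Let $\cR$ and $\cS$ be the relations on cross sections $X\subset\Omega_{1}$ and $Y\subset\Omega_{2}$, and let $M=W^{p}(\cR;L^{p})$. By Lemma \ref{section}, there is a weak$^{*}$ continuous algebra isomorphism $\theta$ from $W^{p}(\cS;L^{p})$ onto $M$. Put $P=\theta(e)$. Then $\theta$ restricts to an isomorphism from $W^{p}(\cS)$ onto $PMP$. We verify the assumption of Lemma \ref{intertwine}.

Let $e_{m}\in B(L^{p})$ be the conditional expectation onto the dyadic intervals of length $2^{-m}$. In $M$ we have $e_{m}\to 1$ weak$^{*}$, so $Pe_{m}P\to P$. Fix $m$ with $Pe_{m}P\neq 0$. Then $S=\theta^{-1}(Pe_{m}P)$ is a nonzero element of $W^{p}(\cS)$, so there is a partial isomorphism $s$ of $\cS$ with $\diag(SU_{s})\neq 0$. Let
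\[T=\theta(SU_{s})=Pe_{m}P\,\theta(U_{s}).\]
For almost every $x$, the operator $T_{x}$ factors through $l^{p}([x];e_{m}L^{p})$, which is isometric to $l^{p}$. By weak$^{*}$ continuity,
\[\sum_{C\in\cD_{n}}\theta(1_{C})T\theta(1_{C})=\theta\Big(\sum_{C\in\cD_{n}}1_{C}SU_{s}1_{C}\Big)\to\theta(\diag(SU_{s}))\neq 0.\]
Thus (\ref{nonzero}) holds. By Lemma \ref{corner}, $\cR|_{X_{1}}$ is isomorphic to $\cS|_{Y_{1}}$ for some sets $X_{1}$ and $Y_{1}$ of positive measure. By ergodicity, $X_{1}$ and $Y_{1}$ are again cross sections. This proves (ii).
\end{proof}
The maps $\kappa$ and (\ref{distribution}) identify $\Omega$, up to null sets, with $X\times[0,1]$ in such a way that the orbits become the sets $[x]\times[0,1]$. So under the conditions of Theorem \ref{main2}, the two actions are orbit equivalent. Zimmer \cite{Zimmer} proved that if free ergodic probability measure preserving actions of two connected simple Lie groups with trivial center and real rank at least two are orbit equivalent, then the groups are isomorphic and the actions are conjugate through an isomorphism of the groups. This gives the consequence stated in the introduction.

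\section{Open problems}
\begin{problem}
Let $1<p<\infty$, $p\neq 2$. Is every algebra isomorphism from $W^{p}(\cS;E)$ onto $W^{p}(\cR;E)$ weak$^{*}$ continuous?
\end{problem}
A positive answer would remove the continuity assumption from Theorems \ref{main2} and \ref{description}. Lemma \ref{continuity} gives only countable additivity on the diagonal.
\begin{problem}
Let $1<p<\infty$, $p\neq 2$. Suppose that there is a unital injective homomorphism from $W^{p}(\cS)$ into $W^{p}(\cR)$. Must there be an isometric one?
\end{problem}
Our argument does not decide this, because surjectivity is needed for (\ref{commutant}).

\end{document}
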